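# Nonlinear Anderson localization for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the cubic Schrödinger equation on $\mathbb Z^d$ with an i.i.d. potential and a prescribed, exponentially decaying initial datum, for instance a single excited site. Suppose that the linear operator is completely localized, as it is for $d=1$ at every disorder and for all $d$ at large disorder. We prove that the solution is almost periodic and exponentially localized, uniformly for all time, with probability tending to one as the nonlinearity tends to zero. The main new ingredient is a quantitative linear independence theorem for the eigenvalues of the Anderson model, regarded as functions of the potential.

## 1. Introduction

Let $H=J\Delta+V$ on $\ell^2(\mathbb Z^d)$, where $J>0$ and $\Delta$ is the adjacency operator. The $V_x$ are i.i.d. with values in $[0,1]$. Their density is Lipschitz and strictly positive on $[0,1]$; the uniform law is an example. We study

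$$i\partial_tu=Hu+g|u|^2u,\qquad u(0)=u_0,\qquad g\in\mathbb R. \tag{1}$$

Does a localized wave packet stay localized forever when $g\ne0$? This question goes back to Fröhlich, Spencer and Wayne [FSW]. It motivated the work of Bourgain and Wang [BW1] on time quasi-periodic linear perturbations. See [FKS2] for a survey.

### Previous results

*Special solutions.* Almost periodic solutions were constructed in [FSW] and by Pöschel [P] for models with no linear hopping, whose unperturbed frequencies are independent parameters. For (1) itself, Albanese and Fröhlich [AF] constructed periodic solutions. Bourgain and Wang [BW2] constructed quasi-periodic solutions at large disorder, and Liu and Wang [LW] did so for $d=1$ at every disorder. These solutions have finitely many frequencies. Their initial data are produced by the construction and depend on $V$.

*Prescribed data.* Localization is known for long finite times, by Wang and Zhang [WZ] and Cong, Shi and Zhang [CSZ]. There are also upper bounds on spreading that grow with time [CS].

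Numerical simulations show spreading at moderate $g$ [PS]. Johansson, Kopidakis and Aubry [JKA] conjectured that a given datum of small norm nevertheless lies on an infinite-dimensional invariant torus with positive probability. To our knowledge, localization for all time was open even for $u_0=\delta_0$, $d=1$ and large disorder.

### The result

Write $|x|$ for the sup norm and $H_B$ for the restriction of $H$ to $B$. A box is a product of finite intervals. Put $Q_B(x,y)=\sum_\phi|\phi(x)\phi(y)|$, summed over an orthonormal eigenbasis of $H_B$. Our hypothesis is complete linear localization:

**(Loc)** There are $C_0,\gamma>0$ such that $\mathbb E\,Q_B(x,y)\le C_0e^{-4\gamma|x-y|}$ for all boxes $B$ and all $x,y\in B$.

This holds for $d=1$ and every $J$ [KS, AW], and for every $d$ when $J$ is small [AM, A, AW].

**Theorem 1.** *Assume (Loc), and let $0<\mu\le\gamma/20$ and $p\ge1$. There is a constant $C$ with the following property. Fix any $u_0$ with $|u_0(x)|\le e^{-\mu|x|}$, any $0<|g|<1/2$ and any $K\ge2$. Then, with probability at least*
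$$1-CK^{-1}-C\big|\log|g|\big|^{-p},$$
*the solution of (1) is an almost periodic function $\mathbb R\to\ell^2(\mathbb Z^d)$ and*
$$\sup_{t\in\mathbb R}|u(t,x)|\le Ke^{-\mu|x|/2}\qquad\text{for all }x\in\mathbb Z^d .$$

In particular, all moments of the wave packet stay bounded for all time.

**Corollary 2.** *Fix $u_0$ as above. For almost every $V$, the set of $g$ for which $\sup_{t,x}e^{\mu|x|/2}|u(t,x)|<\infty$ has Lebesgue density one at $g=0$.*

The good event depends on $u_0$ and $g$. We make no claim about its complement, or about large $g$.

### Method

In the eigenbasis of $H$, the datum excites infinitely many modes with exponentially small amplitudes. The number of harmonics of size at least $e^{-L}$ is subexponential in $L$. A KAM scheme therefore converges if the integer combinations of the nonlinear frequencies are not too small (§2).

The difficulty is to prove this non-resonance condition. The eigenvalues are not independent, resonant clusters of every size occur, and a prescribed datum leaves no amplitudes to vary. Existing estimates on combinations of eigenvalues [FKS1, LW] concern a fixed number of eigenvalues in one dimension.

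We show that every linear combination of eigenvalues has a derivative in some $V_x$, of controlled order, that is not too small (§§3–4). The idea is that high derivatives at a distant site, nearly resonant with a given eigenvalue, single out that eigenvalue. The bound is strong enough to survive the nonlinear frequency shifts (§5). We work in a finite box, uniformly in its size, and remove the box in §6.

## 2. A KAM theorem with the inverse divisors as variables

We use Moser's counterterm method [M], with the expansion around a torus of [B, BMP]. We treat the inverse small divisors as independent complex variables. All dependence on parameters will then follow from Cauchy estimates.

Let $A$ be a finite set with weights $w_a\ge1$, and put $W(k)=\sum_a|k_a|w_a$ for $k\in\mathbb Z^A$. Fix $\mu>0$ and $0<\rho<1$. Constants in this section depend only on $\mu$ and $\rho$.

Regard $z_a,\bar z_a$ as independent complex variables, and set
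$$|z|=\max_a e^{0.85\mu w_a}\max(|z_a|,|\bar z_a|).$$
For $F=\sum F_{\alpha\alpha'}z^\alpha\bar z^{\alpha'}$ and $0.7\le\sigma\le0.85$, set
$$\|F\|_\sigma=\sum|F_{\alpha\alpha'}|\,e^{\mu(2.5W^*-\sigma W)},\qquad \|F\|=\|F\|_{0.7}.$$
Here $W=W(\alpha+\alpha')$, and $W^*$ is the largest weight occurring in the monomial (zero for constants). For $\chi=(\chi_k)_{k\ne0}$, put $\|\chi\|=\sup_k|\chi_k|e^{-W(k)^\rho}$.

A point is *real* if each $\bar z_a$ is the conjugate of $z_a$. A series is real if it is real at real points. We call $\chi$ real if $\chi_{-k}=-\chi_k\in\mathbb R$.

**Proposition 3.** *There are $\epsilon_0>0$ and a holomorphic map $\mathcal N(\chi,P,z^0)\in\mathbb C^A$, defined for $\|\chi\|<1$, $\|P\|<\epsilon_0$, $|z^0|<1/8$, with the following properties.*

1. *$\|\mathcal N\|_{\ell^1}\le C\|P\|$, and $\mathcal N$ is real for real arguments.*
2. *Suppose that $P,z^0,\lambda,\omega$ are real, that $\chi_k=1/(k\cdot\omega)$ for all $k\neq0$, and that $\omega=\lambda+\mathcal N(\chi,P,z^0)$. Then the solution of $i\dot z_a=\lambda_az_a+\partial_{\bar z_a}P$ with $z(0)=z^0$ is*
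$$z(t)=\Psi(e^{-it\omega}\zeta).$$
*Here $\zeta$ is real, $|\zeta|\le1/4$, and $\Psi$ is holomorphic on $|z|<1/2$ with $|\Psi_a(z)-z_a|\le e^{-1.65\mu w_a}$.*
3. *On its domain, the value of $\mathcal N$ does not depend on the weights or on sign changes of the coordinates. If $P$ involves only the indices in $A'\subset A$, then $\mathcal N$ vanishes off $A'$ and can be computed in $A'$.*

**Proof.** *Basic estimates.* Let $\{F,G\}=-i\sum_a(\partial_{z_a}F\,\partial_{\bar z_a}G-\partial_{\bar z_a}F\,\partial_{z_a}G)$. Contracting two monomials at the index $a$ gives
$$W=W_1+W_2-2w_a,\qquad W^*\le W_1^*+W_2^*-w_a.$$
Since $2\sigma<2.5$, the factor in the norm is submultiplicative. Degrees are at most $W$, so
$$\|\{F,G\}\|_\sigma\le \frac{C}{\delta\delta'}\|F\|_{\sigma-\delta}\|G\|_{\sigma-\delta'}.$$
Writing $\operatorname{ad}F=\{F,S\}$ and iterating, we get
$$\|\operatorname{ad}^jF\|_{\sigma+\delta}\le(Cj\delta^{-2}\|S\|_\sigma)^j\|F\|_\sigma. \tag{2}$$
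Let $\mathcal X$ multiply $z^\alpha\bar z^{\alpha'}$, $\alpha\ne\alpha'$, by $-i\chi_{\alpha-\alpha'}$. Then
$$\|\mathcal XF\|_{\sigma+\delta}\le\exp(C\delta^{-\rho/(1-\rho)})\|F\|_\sigma. \tag{3}$$

*Projections.* Let $I\in\mathbb C^A$ satisfy $|I_a|<\frac14e^{-1.7\mu w_a}$. Put $y_a=z_a\bar z_a$, and $\hat\xi=\xi\cdot(y-I)$ for $\xi\in\mathbb C^A$. Bracketing with $\hat\xi$ multiplies a monomial by $\pm i(\alpha-\alpha')\cdot\xi$, so
$$\|\{\hat\xi,S\}\|_{\sigma+\delta}\le C\delta^{-1}\|\xi\|_\infty\|S\|_\sigma. \tag{4}$$
Write uniquely $F=\sum_kF_k(y)z^{k_+}\bar z^{k_-}$, and define
$$\Pi_0F=\sum_{k\ne0}F_k(I)z^{k_+}\bar z^{k_-},\quad \Pi_1F=\sum_{k\ne0}\nabla F_k(I)\cdot(y-I)z^{k_+}\bar z^{k_-},\quad [F]=\nabla F_0(I).$$
Define $\Pi_2$ by
$$F=F_0(I)+\Pi_0F+\Pi_1F+\widehat{[F]}+\Pi_2F.$$
These projections are bounded in each $\|\cdot\|_\sigma$ by an absolute constant, because replacing a factor $y_a$ by $I_a$ gains a factor $1/4$ and does not increase $W^*$. Also $\|\xi\|_{\ell^1}\le\|\hat\xi\|_\sigma$.

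Let $\mathcal I$ be the closed ideal generated by the $y_a-I_a$. Then $\Pi_1F\in\mathcal I$, and the range of $\Pi_2$ is $\mathcal I^2$. Since $\{y_a,y_b\}=0$,
$$\{\mathcal I^2,\cdot\}\subset\mathcal I,\qquad \{\mathcal I^2,\mathcal I\}\subset\mathcal I^2. \tag{5}$$

*Iteration.* A state consists of a series $G$ and a linear map $\mathcal K$ from $(\mathbb C^A,\|\cdot\|_\infty)$ to series. Initially $G=P$ and $\mathcal K=0$. Suppose both are small in $\|\cdot\|_\sigma$, with $\sigma\le0.8$. Put
$$Z=\Pi_2G,\qquad e=\|\Pi_0G\|_\sigma+\|\Pi_1G\|_\sigma+\|\widehat{[G]}\|_\sigma .$$
Define $\xi,F,B_0$ by the linear system
$$F=G+\mathcal K\xi,\qquad B_0=-\Pi_0F,\qquad \xi=-[F+\{Z,\mathcal XB_0\}]. \tag{6}$$
The part of the last right side that is linear in $\xi$ has norm at most $1/2$ on $\ell^\infty$. To see this, use the fixed loss from $0.8$ to $0.85$ in the estimates above. So (6) has a unique solution, and $\|\xi\|_\infty\le Ce$. Set
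$$B_1=-\Pi_1(F+\{Z,\mathcal XB_0\}),\qquad B=B_0+B_1,\qquad S=\mathcal XB.$$
The next state is
$$G^+=e^{\operatorname{ad}}(F+\hat\xi)+\sum_{j\ge1}\frac{\operatorname{ad}^{j-1}B}{j!},\qquad \mathcal K^+\xi'=e^{\operatorname{ad}}(\hat\xi'+\mathcal K\xi')-\hat\xi'.$$
By (5) and (6), $F+\hat\xi+B+\{Z,S\}\in\mathbb C+\mathcal I^2$. The rest of $G^+$ is
$$\{F-Z+\hat\xi,S\}+\sum_{j\ge2}\frac{\operatorname{ad}^j(F+\hat\xi)+\operatorname{ad}^{j-1}B}{j!},$$
which is quadratic in $e$.

Let $\sigma_n$ increase from $0.7$ to $0.8$ with increments $c(n+1)^{-2}$. By (2)–(4), there are $\Gamma_n=\exp(C(n+1)^C)$ such that
$$e_{n+1}\le\Gamma_ne_n^2,$$
and such that $\hat\xi_n$, $S_n$, $G_{n+1}-G_n$ and $\mathcal K_{n+1}-\mathcal K_n$ have norm at most $\Gamma_ne_n$ at $\sigma_{n+1}$. Since $\sum2^{-n}\log\Gamma_n<\infty$, we obtain $e_n\le(C\|P\|)^{2^n}$ and $\sum\Gamma_ne_n\le C\|P\|$. This preserves the smallness assumption. All limits are holomorphic in $(\chi,P,I)$, and $G_\infty\in\mathbb C+\mathcal I^2$. Put $\Xi=\sum\xi_n$.

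*Conjugacy.* On $|z|\le1$, the derivatives of $S_n$ in $z_a$ and $\bar z_a$ are bounded by $C\|S_n\|_{0.8}e^{-1.65\mu w_a}$. Let $\Phi_n$ be the time-one flow of $S_n$. By Cauchy estimates, $\Psi_n=\Phi_0\circ\dots\circ\Phi_{n-1}$ converges on $|z|<1/2$ to a symplectic map $\Psi$, with
$$|\Psi_a(z)-z_a|\le C\|P\|e^{-1.65\mu w_a}.$$
The same bound holds for the barred components.

If $\chi_k=1/(k\cdot\omega)$, then $\{\omega\cdot y,S\}=B$. Induction gives
$$\Big(\omega\cdot y+P+\sum_{j<n}\hat\xi_j\Big)\circ\Psi_n=\omega\cdot y+G_n,\qquad \hat\xi'\circ\Psi_n=\hat\xi'+\mathcal K_n\xi'.$$
Since $dG_\infty=0$ on $\{y=I\}$, the map $\Psi$ takes the linear flow with frequency $\omega$ on that set to the flow of $(\omega+\Xi)\cdot y+P$.

*The initial condition.* Substitute $I_a=\zeta_a\bar\zeta_a$. Then $\Psi(\zeta)-\zeta$ is holomorphic on $|\zeta|<1/2$ and has size at most $C\|P\|$. Hence $\zeta\mapsto z^0+\zeta-\Psi(\zeta)$ is a contraction of $|\zeta|\le1/4$. Iterate it from $z^0$, and put $\mathcal N=-\Xi$ at the fixed point.

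Every step preserves reality. The formulas do not involve the weights, commute with sign changes, and introduce no new variables. This proves (3). ∎

## 3. Linear estimates

From now on constants may depend on $d,J,C_0,\gamma,\mu,p$ and the density, and on nothing else. Put
$$R_0=\frac1{2\mu}\log\frac1{|g|},\qquad \langle x\rangle=R_0+|x|.$$
We may assume that $R_0$ is large. Until §6 we work on $\Lambda=[-N,N]^d$ with $N\ge R_0$, and write $H=H_\Lambda$.

We use three standard facts, valid for every finite $B$.

* **(S1)** If $n_I$ is the number of eigenvalues of $H_B$ in an interval $I$, then $\mathbb E[n_I(n_I-1)\cdots(n_I-j+1)]\le(C|I||B|)^j$. These are the Wegner, Minami and higher estimates [CGK]. In particular, the probability that two eigenvalues lie within $\epsilon$ of each other is at most $C\epsilon|B|^2$.
* **(S2)** $\mathbb P(|(E-H_B)^{-1}(x,y)|>t)\le Ct^{-1/2}$ for real $E$ [AM].
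* **(S3)** If $f\ge0$ is a random function independent of $V_y$, then $\mathbb E\,f(H_B)(y,y)\le C\,\mathbb E\int f(E)\,dE$. This is spectral averaging [AW].

Let $(\lambda_a,\phi_a)_{a\in A}$ be the real normalized eigenpairs of $H$. Let the *center* $x_a$ be a maximum point of $|\phi_a|$. Put
$$w_a=\langle x_a\rangle,\qquad A_L=\{a:w_a\le L\}.$$
By (Loc) and Markov's inequality, outside probability $CR_0^{-p}$ we have $Q_\Lambda(x,y)\le\langle x\rangle^Ce^{-2\gamma|x-y|}$ for all $x,y$. Consequently
$$|\phi_a(y)|\le w_a^Ce^{-\gamma|y-x_a|}. \tag{7}$$
At least half the mass of $\phi_a$ then lies within $C\log w_a$ of $x_a$. It follows that
$$\phi_a(x_a)^2\ge c(\log w_a)^{-d},\qquad \#A_L\le CL^d. \tag{8}$$
Likewise, a ball of radius $t\ge\log^2L$ contains at most $Ct^d$ centers from $A_{3L}$.

Let $R$ be a power of two with $R_0\le R\le8N$. We use the following parameters, rounding lengths and degrees to integers:
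$$\ell=\log R,\quad Y=e^{\sqrt\ell},\quad \eta=(\log\ell)^{-5},\quad s=Y^4,\quad h=Y^{-8d-3},\quad r=Y^{8+5/d}.$$
Thus $Y=R^{o(1)}$, $Y$ exceeds every power of $\ell$, and $hr^d=Y^2$. A quantity is *negligible* if it is $O(e^{-c\ell^2})$.

Put $\mathcal A=A_{3R}$. For $x\in\Lambda$ with $\langle x\rangle\le2R$, define
$$m_x(z)=\sum_{b\in\mathcal A}\frac{\phi_b(x)^2}{z-\lambda_b},\qquad \kappa_a(x)=\sum_{b\in\mathcal A\setminus\{a\}}\frac{\phi_b(x)^2}{\lambda_a-\lambda_b}.$$
The spectrum lies in $[E_-,E_+]=[-2dJ,1+2dJ]$. Fix a grid of $[E_-+\eta,E_+-\eta]$ with mesh at most $h$ and $O(1/h)$ points. We use the following terms.

* An index $b$ is *far* from $x$ if $|x_b-x|>3\ell^2$, and *near* otherwise.
* It is a *bulk* index if $\lambda_b\in[E_-+\eta,E_+-\eta]$, and an *edge* index otherwise.
* An index $j$ is a *resonator* if the eigenvalues $\lambda_b$ with $|x_b-x_j|\le s$ are pairwise at least $hY$ apart.

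**Proposition 4.** *On the event (7), and outside probability $CR^{-p}$, the following hold for all distinct $a,b\in\mathcal A$ and all $x\in\Lambda$ with $\langle x\rangle\le2R$.*

* **(a)** $|\lambda_a-\lambda_b|\ge R^{-C}$.
* **(b)** $|\phi_a(x)|\ge R^{-C(1+|x-x_a|)}$.
* **(c)** *If $a$ is far from $x$, then $|\kappa_a(x)|\ge R^{-C}$. If $b$ is also far, then $|\kappa_a(x)-\kappa_b(x)|\ge R^{-C}$.*
* **(d)** *Every interval of length $64h\ell^{2d}$ contains at most $Y^{5/2}$ eigenvalues centered within $r\ell^4$ of $x$.*
* **(e)** *At most $\ell^2$ edge indices are centered within $\ell^9$ of $x$.*
* **(f)** *Every cube of side $r$ in $\Lambda$ that meets $\{\langle y\rangle\le R\}$ contains, for each grid point $E$, the center of a resonator $j$ with $|\lambda_j-E|\le h$.*

**Proof.** By (Loc), we may assume that the eigenfunctions of every box in $\Lambda\cap[-4R,4R]^d$ satisfy (7) with prefactor $R^C$. This gives a *transfer principle*. Suppose that $n$ eigenfunctions of one box have eigenvalues in $I$, and that a second box coincides with the first within distance $\ell^2$ of their centers. Their restrictions are almost orthonormal approximate eigenvectors. So the second box has $n$ eigenvalues at negligible distance from $I$. The same applies to the eigenfunctions of $H$ indexed by $\mathcal A$.

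**(a) and (d).** Transfer to a slightly larger box containing the centers, and apply (S1). In (d) it suffices to consider $O(1/h)$ intervals. Each has $C|I||B|\le Y^2\ell^C$, and we take $j=Y^{5/2}$.

We record a consequence of (7) and (a). Let $\pi_R$ be the projection on the span of the $\phi_b$, $b\in A_{3R}$. If $|\psi(y)|\le R^Ce^{-\gamma|y-y_0|/2}$ and $\langle y_0\rangle\le2R$, then
$$\|(1-\pi_R)\psi\|_2\le e^{-cR}. \tag{9}$$
If, moreover, $\psi$ is a real unit vector and $\|(H-E)\psi\|_2\le\epsilon$, then for some $a\in A_{3R}$ and some sign,
$$|\lambda_a-E|+\|\psi\mp\phi_a\|_2\le R^C\epsilon+e^{-cR}. \tag{10}$$

*Two bounds at fixed energy.* Each bound below fails with probability at most $R^{-q}$. Here $q$ is arbitrary, $C$ depends on $q$, and $n\le R^{2}$.

First, let $\mathcal P$ be a polynomial of degree at most $j\le2$ in each of $n$ potentials, with coefficients depending on the other potentials. Let $\mathcal P_{\rm top}$ be the coefficient of the product of their $j$-th powers. Then
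$$|\mathcal P|\ge R^{-Cn}|\mathcal P_{\rm top}|. \tag{11}$$
Indeed, the last variable is unlikely to lie within $R^{-C}$ of a root. Now apply induction to the leading coefficient in that variable.

Second, if $D\subset D'$, $|D'\setminus D|=n$ and $E\in[E_-,E_+]$, then
$$|\det(E-H_{D'})|\le R^{Cn}|\det(E-H_D)|. \tag{12}$$
The ratio is the determinant of an $n\times n$ Schur complement, whose entries are at most $R^C$ by (S2).

**(b).** The case $x=x_a$ is (8). Fix $y\ne x$, and let
$$\Gamma(E)=\operatorname{adj}(E-H)_{xy}\big/\det(E-H_{\Lambda\setminus\{y\}}).$$
This does not depend on $V_y$. It equals $\phi_a(x)/\phi_a(y)$ at $E=\lambda_a$ whenever $\phi_a(y)\ne0$.

Take a shortest lattice path from $y$ to $x$. Let $S$ be the set of its neighbors in $\Lambda$, and $D$ the rest of $\Lambda$. The numerator of $\Gamma$ is affine in each potential on $S$. Deleting $S$ isolates the path, so the top coefficient is $\pm J^{|x-y|_1}\det(E-H_D)$. By (11) and (12), for each fixed $E$,
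$$|\Gamma(E)|\ge R^{-C|x-y|}$$
outside probability $R^{-q}$. Apply (S3) to the indicator of the energies in $[E_-,E_+]$ at which this fails. Since $\phi_a(x_a)^2\ge1/R$, a union bound over $x$ and $y$ proves (b).

**(c).** Let $B$ be the ball of radius $\ell^2$ about $x$ in $\Lambda$, and put $m_B(E)=(E-H_B)^{-1}(x,x)$. For fixed $E$, (12) gives $|m_B(E)|\ge R^{-C}$, and (S1) gives $\|(E-H_B)^{-1}\|\le R^C$.

For fixed $E,E'$, write $1/m_B(E)-1/m_B(E')$ over the denominator $\det(E-H_{B\setminus\{x\}})\det(E'-H_{B\setminus\{x\}})$. The numerator has degree at most two in each potential neighboring $x$. Its top coefficient is
$$(E-E')\det(E-H_D)\det(E'-H_D),$$
where $D$ is $B$ without $x$ and its neighbors. Hence (11) and (12) give
$$|m_B(E)-m_B(E')|\ge R^{-C}|E-E'|.$$
By independence and a union bound, these estimates hold for all eigenvalues $E,E'$ of all boxes in $\Lambda\cap[-4R,4R]^d$ that are disjoint from $B$.

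If $a$ is far, transfer gives such an eigenvalue $E_a$ negligibly close to $\lambda_a$. Consider
$$\psi=\sum_{b\in\mathcal A\setminus\{a\}}\frac{\phi_b(x)\phi_b}{\lambda_a-\lambda_b}.$$
It satisfies $|\psi(y)|\le R^Ce^{-\gamma|x-y|}$ and $(\lambda_a-H)\psi=\pi_R\delta_x-\phi_a(x)\phi_a$. Therefore $(E_a-H_B)1_B\psi-\delta_x$ is negligible. So $\kappa_a(x)=\psi(x)$ is negligibly close to $m_B(E_a)$. Together with (a), this proves (c).

**(e).** This is a Lifshitz tail argument. We treat the lower edge; the upper edge is symmetric. After multiplication by $(-1)^{\sum y_i}$, the quadratic form of $H-E_-$ is $J\|\nabla\psi\|^2+\sum V_y|\psi(y)|^2$.

Choose $c_0>0$ with $\mathbb P(V_y\ge c_0)\ge3/4$. Tile $\mathbb Z^d$ by cubes of side $q=(\log\ell)^2$. Call a cube bad if $V_y\ge c_0$ at fewer than half of its sites. This has probability at most $e^{-cq}$. On every other cube, the Poincaré inequality bounds the form below by $cq^{-2}>2\eta$.

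Restrict the eigenfunctions in question to the ball of radius $2\ell^9$ about $x$. They span a space of the same dimension, on which the form is at most $2\eta$. No nonzero vector of this space vanishes on all bad cubes. The probability that $\ell$ bad cubes meet the ball is at most $(C\ell^{9d}e^{-cq})^\ell$, which is less than any power of $1/R$. Outside this event the dimension is at most $\ell q^d\le\ell^2/2$.

**(f).** Fix a grid point $E$, and concentric cubes $B'\subset B\subset\Lambda$ of radii $s$ and $3s$. For an interval $I$, let $\mathcal E(I)$ be the event that

* the eigenvalues of $H_B$ are pairwise at least $2hY$ apart, and
* some eigenfunction with eigenvalue in $I$ has mass at least $1/R$ in $B'$.

We claim that
$$\mathbb P\,\mathcal E([E-h/2,E+h/2])\ge hs^dY^{-o(1)}. \tag{13}$$
Put $\theta=s^{-d}Y^{-1}$ and $I=[E-\theta,E+\theta]$. Let $\Omega$ be the event that all potentials in $B$ lie in $[2\theta,1-2\theta]$. We first bound the density of states from below, in the manner of [W, HM].

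Let $U\subset B'$ be a cube of side $q=\eta^{-d-1}$. Consider the configurations in $\Omega$ with $V\in[\eta/8,\eta/4]$ on $U$. They have probability at least $(c\eta)^{|U|}$. Let $n_t(E')$ count the eigenvalues of $H_B+t1_U$ that are at most $E'$, and put $t_1=1-3\eta/8$. First-order perturbation theory gives
$$\int_0^{t_1}\operatorname{tr}\big(1_U1_I(H_B+t1_U)\big)\,dt=\int_I\big(n_0(E')-n_{t_1}(E')\big)\,dE'.$$
Decoupling $U$ is a perturbation of rank $O(q^{d-1})$. So the last integrand is at least the number of eigenvalues of $J\Delta_U$ in $(E'-1+\eta/4,E'-\eta/4]$, minus $Cq^{d-1}$. This interval meets $[-2dJ,2dJ]$ in length at least $\eta/2$. The eigenvalues are $2J\sum_i\cos(\pi j_i/(q+1))$ with $1\le j_i\le q$. Hence the integrand is at least $c(\eta q)^d-Cq^{d-1}\ge1$.

The shifts by $t1_U$ stay in $\Omega$ and change the probability density by a factor at most $C^{|U|}$. Thus
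$$\mathbb E\big[1_\Omega\operatorname{tr}(1_U1_I(H_B))\big]\ge(c\eta)^{|U|}\theta=\theta Y^{-o(1)}.$$
Summing over disjoint cubes $U$ gives
$$\mathbb E\big[1_\Omega\operatorname{tr}(1_{B'}1_I(H_B))\big]\ge Y^{-1-o(1)}.$$
By (S1), configurations with $n_I\ge2$ contribute at most $C(\theta|B|)^2\le CY^{-2}$. Among those with $n_I=1$, a gap smaller than $2hY$ contributes at most $ChY|B|^2\le CY^{-2}$, and mass less than $1/R$ contributes at most $1/R$. Therefore $\mathbb P(\Omega\cap\mathcal E(I))\ge Y^{-1-o(1)}$.

Now add a constant $t\in[-2\theta,2\theta]$ to all potentials in $B$. This preserves gaps and eigenfunctions. On $\Omega$ it changes the density by a factor at most $e^{C\theta|B|}\le2$. Each configuration in $\Omega\cap\mathcal E(I)$ is moved into the event in (13) for a set of $t$ of length at least $h$. Averaging over $t$ bounds the probability of that event below by $ch\theta^{-1}Y^{-1-o(1)}$. This is (13).

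A cube of side $r$ contains $c(r/s)^d$ disjoint cubes $B$. The probability that the event in (13) fails for all of them is at most $\exp(-Y^{2-o(1)})$. If it occurs for $B$, then (10) gives an index $j$ with $|\lambda_j-E|\le h$ and center within $\ell^2$ of $B'$. Transfer from $\Lambda$ to $B$ shows that $j$ is a resonator. ∎

Let $\mathcal G$ be the set of potentials on $\Lambda$ for which (7) holds and (a)–(f) hold at all these scales $R$. Then
$$\mathbb P(\mathcal G)\ge1-CR_0^{-p}.$$
On $\mathcal G$, statements (a), (9) and (10) also hold for $R>8N$, since all weights are at most $2N$.

## 4. Quantitative independence of the eigenvalues

Fix $V\in\mathcal G$ and a scale $R$ as in Proposition 4. For $k\in\mathbb R^{\mathcal A}$, define
$$d_{x,n}(k)=\frac1n\sum_{b\in\mathcal A}k_b\operatorname*{Res}_{z=\lambda_b}m_x(z)^n.$$
The eigenvalue of $\pi_R(H+t1_{\{x\}})\pi_R$ near $\lambda_b$ solves $z-\lambda_b=t(z-\lambda_b)m_x(z)$. By Lagrange inversion, $d_{x,n}(k)$ is the coefficient of $t^n$ in the combination of these eigenvalues with coefficients $k_b$.

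**Theorem 5.** *Let $T=T(R)=Y^{14}$. For every $a_0\in A_R$ and $k\in\mathbb R^{\mathcal A}$,*
$$|k_{a_0}|\le e^T\mathcal D+R^{-2}\|k\|_\infty,\qquad \mathcal D=\max_{|x-x_{a_0}|\le T,\ 1\le n\le T}|d_{x,n}(k)|.$$

**Proof.** Normalize $\|k\|_\infty=1$.

*Test polynomials.* Fix $x$ with $|x-x_{a_0}|\le T$, and omit it from $m_x$ and $\kappa_b(x)$. Let $a$ be a far index, and $\mathcal C$ a set of other far indices. For $n,M\ge1$ put
$$f(X)=\Big(\frac X{\kappa_a}\Big)^n\prod_{b\in\mathcal C}\Big(\frac{X-\kappa_b}{\kappa_a-\kappa_b}\Big)^M,\qquad F(X)=\int_0^Xf,\qquad \mathsf r_b=\operatorname*{Res}_{z=\lambda_b}F(m(z)).$$
Assume that the degree $D=n+M|\mathcal C|$ of $f$ is less than $T$. By (a) and (c), the coefficients of $f$ have absolute sum at most $R^{CD}$. Hence
$$\Big|\sum_bk_b\mathsf r_b\Big|\le R^{CD}\mathcal D,\qquad |\mathsf r_b|\le R^{CD},\qquad \sum_b\mathsf r_b=0. \tag{14}$$
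The second bound follows by integrating over a circle of radius $R^{-C}$. The identity holds because $F(m(z))=O(z^{-2})$ at infinity.

Let $b$ be far. On the circle $|z-\lambda_b|=|\phi_b(x)|$ we have
$$|m(z)-\kappa_b|\le\epsilon_b:=R^C|\phi_b(x)|\le e^{-\gamma|x_b-x|/2}.$$
Integrating $F(m)-F(\kappa_b)$ over this circle gives
$$|\mathsf r_b|\le\epsilon_b\sup_{|X-\kappa_b|\le\epsilon_b}|f(X)|. \tag{15}$$
In particular,
$$|\mathsf r_b|\le R^{CD}e^{-\gamma|x_b-x|/2}\quad(b\text{ far}),\qquad |\mathsf r_b|\le R^{CD}e^{-\gamma M|x_b-x|/2}\quad(b\in\mathcal C). \tag{16}$$
All roots of $f$ are at distance at least $R^{-C}$ from $\kappa_a$, and $f(\kappa_a)=1$. On the circle around $\lambda_a$ we therefore have $F(m)-F(\kappa_a)=m-\kappa_a+O(R^C\epsilon_a^2)$. Using (b),
$$|\mathsf r_a|\ge\tfrac12\phi_a(x)^2\ge R^{-C|x-x_a|}. \tag{17}$$

*Step 1: a resonator identifies two coefficients.* Let $j$ be a resonator with $|x_j-x_{a_0}|\le r$. Suppose that $|\lambda_a-\lambda_j|\le3h$ and $|x_a-x_j|\le2r$. We claim that
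$$|k_a-k_j|\le e^{T/4}\mathcal D+e^{-r}. \tag{18}$$
Assume $a\ne j$ and take $x=x_j$. Since $j$ is a resonator, $|x_a-x|>s$, so $a$ is far.

In $\kappa_a$, the term $j$ has modulus at least $\ell^{-2d}/(3h)$. The other near terms sum to at most $2/(hY)$ in modulus, and the far terms are negligible. Thus
$$|\kappa_a|\ge\ell^{-2d}/(4h).$$
Around each near eigenvalue draw a disc of radius $h_1\in[16h\ell^{2d},32h\ell^{2d}]$. These discs are disjoint. Choose $h_1$ so that their boundaries stay at distance $R^{-C}$ from all $\lambda_b$, $b\in\mathcal A$.

Outside the discs, the near part of $m$ has modulus at most $1/h_1\le|\kappa_a|/4$. Hence $|m|\le|\kappa_a|/3$ on their boundaries. Also $|\kappa_b|+\epsilon_b\le|\kappa_a|/3$ for each far $b$ with $\lambda_b$ outside the discs.

Let $\mathcal C$ consist of the far $b\ne a$ with $\lambda_b$ in a disc and $|x_b-x|\le r\ell^4$. By (d), $|\mathcal C|\le C\ell^{2d}Y^{5/2}\le Y^3$. Every $b\in\mathcal C$ has $|x_b-x|>s$, again because $j$ is a resonator. Choose
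$$n=r\ell^2,\qquad M=r/Y^3.$$
Then $R^{CD}\le e^{Cr\ell^3}$. For $|X|\le|\kappa_a|/3$, both $|f(X)|$ and $|F(X)|$ are at most $3^{-n}R^{Cr}\le e^{-n}$.

We now have $|\mathsf r_b|\le e^{-n}$ for every far $b\ne a$:

* If $\lambda_b$ is outside the discs, use (15).
* If $|x_b-x|>r\ell^4$, use the first bound in (16).
* If $b\in\mathcal C$, use the second bound in (16) and $Ms=rY$.

For near $b$, the residue $\mathsf r_b$ equals the contour integral of $F(m)/2\pi i$ around its disc, minus the far residues in that disc. The integral is at most $e^{-n}$, and $\lambda_a$ lies in the disc of $j$. Therefore
$$\sum_bk_b\mathsf r_b=(k_a-k_j)\mathsf r_a+O(R^Ce^{-n}).$$
Now (14) and (17) give (18).

*Step 2: the bulk coefficients agree.* Take a cube of side $r$ in $\Lambda$ containing $x_{a_0}$, and the resonators that (f) provides in it. Estimate (18) applies to the resonators of consecutive grid points. It also links each bulk index centered within $\ell^9$ of $x_{a_0}$ to one of them. So there is $k_*\in[-1,1]$ such that all these bulk indices satisfy
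$$|k_b-k_*|\le\Theta:=e^{T/3}\mathcal D+e^{-r/2}. \tag{19}$$

*Step 3: the edge coefficients agree with them.* Let $\mathcal E$ be the set of edge indices centered within $\ell^9$ of $x_{a_0}$. By (e), $|\mathcal E|\le\ell^2$. A coordinate segment in $\Lambda$ of length $\ell^7$ starting at $x_{a_0}$ therefore contains a site $x$ at distance at least $\ell^4$ from all their centers.

Let $a\in\mathcal E$ with $|x_a-x_{a_0}|\le\ell^2$. Use the test polynomial at $x$ with
$$\mathcal C=\mathcal E\setminus\{a\},\qquad n=1,\qquad M=\ell^5.$$
Then $R^{CD}\le e^{C\ell^8}$ and $|\mathsf r_a|\ge e^{-C\ell^8}$. By (16), $|\mathsf r_b|\le e^{-c\ell^9}$ if $b\in\mathcal C$ or $|x_b-x_{a_0}|>\ell^9$. All remaining $b\ne a$ satisfy (19). Since the residues sum to zero, we may replace $k_b$ by $k_b-k_*$ in (14). This gives
$$|k_a-k_*|\le e^{C\ell^8}(\mathcal D+\Theta)+e^{-c\ell^9}.$$

*Step 4: the common value is small.* We have shown that $|k_b-k_*|\le e^{T/2}\mathcal D+e^{-\ell^8}$ whenever $|x_b-x_{a_0}|\le\ell^2$. Now
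$$d_{x_{a_0},1}(k)=\sum_bk_b\phi_b(x_{a_0})^2,$$
and these indices carry all but a negligible part of the total weight $1$. Thus $|k_*|\le2e^{T/2}\mathcal D+R^{-3}$, and the theorem follows. ∎

## 5. The nonlinear frequencies are non-resonant

Put
$$\beta=\frac{d+1}{d+2},\qquad \rho=\beta^{1/3}.$$
Then $\frac d{d+1}<\beta<\rho^2<\rho<1$. In this section, scales are powers of two that are at least $\sqrt{R_0}$. Note that $W(k)\ge R_0$ for $k\ne0$, and that $A_L$ is empty for $L<R_0$.

On $\mathcal G$ we have
$$\#\{k\in\mathbb Z^A:W(k)\le L\}\le\exp(CL^{d/(d+1)}\log L). \tag{20}$$
Indeed, by (8), at most $CL^{d/(d+1)}$ indices have weight below $L^{1/(d+1)}$. On the other indices, $\sum|k_a|\le L^{d/(d+1)}$.

### 5.1. Definition of the frequencies

Rescale $\tilde u=|g|^{1/2}u$. The coupling becomes $\pm1$, and $|\tilde u_0(y)|\le e^{-\mu\langle y\rangle}$.

Call a family $(\psi_a)_{a\in A'}$, $A'\subset A$, *admissible* if $|\psi_a(y)|\le w_a^Ce^{-\gamma|y-x_a|/2}$. Its *data* are
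$$P=\pm\frac12\sum_y\Big(\sum_az_a\psi_a(y)\Big)^2\Big(\sum_a\bar z_a\psi_a(y)\Big)^2,\qquad z^0_a=\sum_y\tilde u_0(y)\psi_a(y),\qquad \bar z^0_a=\sum_y\overline{\tilde u_0(y)}\psi_a(y),$$
where $\psi_a=0$ off $A'$. We measure data by $\|P\|+|z^0|$. The data of $(\phi_a)_{a\in A}$ describe the rescaled equation on $\Lambda$ in the eigenbasis.

**Lemma 6.** *The data of an admissible family have size at most $e^{-cR_0}$. Deleting indices of weight greater than $L$ changes them by at most $e^{-cL}$. If two admissible families have the same index set and differ by at most $\epsilon$ in sup norm, their data differ by at most $\sqrt\epsilon$.*

**Proof.** We use only the decay rate $\gamma/4$. Consider four indices with largest weight $W^*$, whose centers have diameter $D$. Their coefficient in $P$ is at most $(W^*)^Ce^{-\gamma D/8}$. Since $W\ge4W^*-3D$, their factor in the norm is at most $e^{-0.3\mu W^*+2.1\mu D}$. The product is at most $(W^*)^Ce^{-0.3\mu W^*}$. Similarly,
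$$|z_a^0|,\ |\bar z^0_a|\le w_a^Ce^{-\mu w_a}. \tag{21}$$
Summing with (8) proves the first two claims. For the third, the difference of the two families is at most $\sqrt{2\epsilon}\,w_a^Ce^{-\gamma|y-x_a|/4}$. Apply the same estimates by multilinearity. ∎

All arguments $(\chi,P,z^0)$ used below have norms tending to zero as $R_0\to\infty$. For such arguments, Proposition 3(1) and Cauchy estimates give
$$\|\mathcal N(\chi,P,z^0)-\mathcal N(\chi',P',z^{0\prime})\|_{\ell^1}\le\tfrac12\|\chi-\chi'\|+C\|P-P'\|+C|z^0-z^{0\prime}|. \tag{22}$$
For real $\omega$, define the cut-off inverse divisors
$$\chi_k(\omega)=\frac{k\cdot\omega}{\max\big((k\cdot\omega)^2,\ e^{-W(k)^\rho/2}\big)}.$$
The map $\omega\mapsto\chi(\omega)$ is $1$-Lipschitz from $\ell^\infty$. Its entries with $W(k)>L$ have norm at most $e^{-3L^\rho/4}$.

Let $V\in\mathcal G$, and let $(P,z^0)$ be the data of $(\phi_a)_{a\in A}$. By (22), the equation
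$$\nu=\mathcal N(\chi(\lambda+\nu),P,z^0)$$
has a unique real solution $\nu(V)$. Put $\omega(V)=\lambda+\nu(V)$. Call $k\ne0$ *resonant* if
$$|k\cdot\omega(V)|<e^{-W(k)^\beta}.$$
If no $k$ is resonant, the cutoff is inactive and Proposition 3(2) applies. The aim of this section is the following estimate.

**Proposition 7.** *The probability that $V\in\mathcal G$ and some $k$ is resonant is at most $e^{-\sqrt{R_0}}$.*

Call $V\in\mathcal G$ *$L$-good* if no $k$ with $W(k)\le L$ is resonant.

### 5.2. Holomorphic approximations

Fix $V\in\mathcal G$, and consider complex perturbations $v\in\mathbb C^\Lambda$ of the potential. Put $\|\psi\|_a=\sup_y|\psi(y)|e^{\gamma|y-x_a|/2}$.

**Lemma 8.** *There is a constant $C_1$ with the following property. For $a\in A_L$ and $\|v\|_\infty\le L^{-C_1}$, there are holomorphic $\lambda_a^L(v)$ and $\phi_a^L(v)$, real for real $v$, such that $\sum_y\phi_a^L(y)^2=1$ and:*

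1. $|\lambda_a^L-\lambda_a|+\|\phi_a^L-\phi_a\|_a\le L^C\|v\|_\infty\le1$.
2. $\|(H+v-\lambda_a^L)\phi_a^L\|_2\le e^{-cL}$, *and $\lambda^L_a$ is an eigenvalue of $\pi_L(H+v)\pi_L$.*
3. $|\lambda_a^{2L}-\lambda_a^L|+\|\phi_a^{2L}-\phi_a^L\|_2\le e^{-cL}$ *on the common domain.*
4. *If $v=t\delta_x$, then* $|\lambda_a^L-\lambda_a|+\|\phi_a^L-\phi_a\|_2\le e^{-\gamma|x-x_a|/2}$.

**Proof.** Let
$$S_L=\sum_{b\in A_{3L}\setminus\{a\}}\frac{\phi_b\phi_b^{\mathsf T}}{\lambda_a-\lambda_b}.$$
Its kernel is at most $L^Ce^{-\gamma|x-y|}$. So it has norm at most $L^C$, both in $\ell^2$ and in $\|\cdot\|_a$. Solve
$$\psi=\phi_a+S_L(v-e)\psi,\qquad e=\phi_a^{\mathsf T}v\psi,$$
by contraction in $\|\cdot\|_a$. Put $\lambda_a^L=\lambda_a+e$ and $\phi_a^L=\psi/\sqrt{\psi^{\mathsf T}\psi}$. This gives (1).

Direct computation gives $(H+v-\lambda_a^L)\psi=(1-\pi_L)(v-e)\psi$. So (2) follows from (9).

For (3), subtract the two fixed point equations in $\ell^2$, where they are also contractive. Then use $\|(S_{2L}-S_L)f\|_2\le L^C\|(1-\pi_L)f\|_2$ and (9).

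For (4), use $\|v\psi\|_2\le|t|L^Ce^{-\gamma|x-x_a|/2}$ in the fixed point equation. ∎

Let $(P^L(v),z^L(v))$ be the data of the admissible family $(\phi_a^L(v))_{a\in A_L}$. Define $\chi_k^L(\omega)=1/(k\cdot\omega)$ if $W(k)\le L$, and $\chi^L_k=0$ otherwise. Put $\epsilon_L=e^{-5L^\beta}$.

**Lemma 9.** *Let $V$ be $L$-good. For $\|v\|_\infty\le\epsilon_L$, there is a holomorphic solution $\nu^L(v)$, real for real $v$, of*
$$\nu=\mathcal N\big(\chi^L(\lambda^L(v)+\nu),P^L(v),z^L(v)\big).$$
*Its divisors with $W(k)\le L$ have modulus at least $\frac12e^{-W(k)^\beta}$. Moreover:*

1. *If $V$ is $2L$-good and $\|v\|_\infty\le\epsilon_{2L}$, then $\|\nu^{2L}(v)-\nu^L(v)\|_{\ell^1}\le e^{-cL^\rho}$.*
2. *If $\langle x\rangle>L$ and $|t|\le\epsilon_L$, then $\|\nu^L(t\delta_x)-\nu^L(0)\|_{\ell^1}\le Ce^{-c(\langle x\rangle-L)}$.*

**Proof.** Consider the ball $\|\nu-\nu(V)\|_{\ell^1}\le e^{-2L^\beta}$. The bound on the divisors holds throughout it, so $\chi^L$ is small and $1$-Lipschitz there. By (22), the right side of the equation is $\frac12$-Lipschitz in $\nu$. By Lemmas 6 and 8(1), it moves the center of the ball by at most
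$$L^C\epsilon_L^{1/2}+e^{-cL^\rho}\le\tfrac12e^{-2L^\beta}.$$
So it has a fixed point in the ball.

For (1) and (2), subtract the two fixed point equations and apply (22). In (1), the data and the eigenvalues differ by $e^{-cL}$, by Lemmas 6 and 8(3). The additional entries of $\chi^{2L}$ have norm at most $e^{-L^\rho/2}$. In (2), use Lemmas 6 and 8(4). ∎

For $L\ge4R_0$, let $L'$ be the power of two in $(L^\rho/2,L^\rho]$. If $V$ is $L'$-good and $0<W(k)\le L/2$, define
$$F_k(v)=k\cdot\big(\lambda^L(v)+\nu^{L'}(v)\big),\qquad \|v\|_\infty\le\epsilon_{L'}.$$
This function is holomorphic and bounded by $CL$. We use the smaller scale $L'$ to enlarge its domain.

**Lemma 10 (transversality).** *There are $x\in\Lambda$ and $1\le n\le T(L)$ such that*
$$|\partial_{v_x}^nF_k(0)|\ge\tfrac14\,n!\,e^{-T(L)}.$$

**Proof.** Choose $a$ maximizing $|k_a|w_a$, and the scale $R$ with $R/4<w_a\le R/2$. Then
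$$2R_0\le R\le\min(L,8N),\qquad \|k\|_\infty\le R|k_a|.$$
Put $T=T(R)$, and apply Theorem 5 to the restriction of $k$ to $A_R$. It gives $x$ and $n\le T$, with $R/5\le\langle x\rangle\le0.6R$, such that the coefficient of $t^n$ in $\sum_{b\in A_R}k_b\lambda_b^R(t\delta_x)$ has modulus at least $\frac12e^{-T}|k_a|$.

Pass from $R$ to $L$ by doubling. By Lemma 8(3) and 8(4), the step from $L_1$ to $2L_1$ changes
$$\sum_{b\in A_{L_1}}k_b\big(\lambda_b^{L_1}(t\delta_x)-\lambda_b\big)$$
by at most $\|k\|_\infty e^{-cL_1}$ on $|t|\le(2L_1)^{-C_1}$. Since $n\le R^{o(1)}$, Cauchy estimates bound the total change in the coefficient by $\|k\|_\infty e^{-cR}$.

For the nonlinear part, start at $L_0=\min(R/8,L')$. By Lemma 9(2), the coefficient of $t^n$ in $\nu^{L_0}(t\delta_x)$ has $\ell^1$ norm at most $e^{-cR+5R^\beta T}$. By Lemma 9(1), each further doubling, from a scale $L_1\ge R/8$, adds at most $e^{-cL_1^\rho+5(2L_1)^\beta T}$. The sum is at most $e^{-cR^\rho}$.

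Thus the coefficient of $t^n$ in $F_k(t\delta_x)$ has modulus at least $|k_a|(\frac12e^{-T}-2Re^{-cR^\rho})$. Since $|k_a|\ge1$, the lemma follows. ∎

**Lemma 11 (comparison).** *Let $V$ be $L'$-good, and let $V'=V+v\in\mathcal G$ with $\|v\|_\infty\le\epsilon_{L'}$. Suppose that $V'$ has a resonant vector whose weight lies in $(L/8,L/4]$. Then some $k$ with $0<W(k)\le L/2$ satisfies*
$$|F_k(v)|\le2e^{-(L/8)^\beta}.$$

**Proof.** Primes on eigenpairs, centers, weights and $\chi$ refer to $V'$. For $a\in A_L$, apply (10) for $V'$ to $\phi_a^L(v)$. After a choice of sign, this gives an eigenpair $(\lambda_a',\phi_a')$ within $e^{-cL}$ of $(\lambda_a^L(v),\phi_a^L(v))$.

In particular, $\|\phi_a'-\phi_a\|_2\le L^C\epsilon_{L'}$. So this identification of indices is injective. By (7) and (8),
$$|x_a'-x_a|\le C\log w_a.$$
The two weights of an index are therefore within a factor of two.

Every eigenfunction of $V'$ with weight at most $L/2$ arises in this way. Indeed, (10) for $V$ places it within $L^C\epsilon_{L'}$ of some $\pm\phi_a$, and the same comparison of centers gives $a\in A_L$.

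By Proposition 3(3), we may compute $\nu^{L'}(v)$ with the indices and weights of $V'$. The family $(\phi_a^{L'}(v))_{a\in A_{L'}}$ is admissible for the primed centers. It includes every index of primed weight at most $L'/2$. By Lemma 8(3), its eigenpairs are within $e^{-cL'}$ of the primed ones. Lemma 6 shows that its data are within $e^{-cL'}$ of those of $V'$.

For $W(k)\le L'$, the lower bound in Lemma 9 shows that the primed cutoff is inactive at $\lambda^{L'}(v)+\nu^{L'}(v)$. So $\chi^{L'}_k$ and $\chi'_k$ agree at that point. Every other $k$ has primed weight greater than $L'/2$. Subtracting the fixed point equations and using (22) gives
$$\|\nu(V')-\nu^{L'}(v)\|_{\ell^1}\le e^{-c(L')^\rho}.$$
The resonant vector of $V'$ corresponds to some $k$ with $W(k)\le L/2$, and
$$|k\cdot\omega(V')-F_k(v)|\le Le^{-cL^{\rho^2}}.$$
Since $\rho^2>\beta$, the lemma follows. ∎

### 5.3. Proof of Proposition 7

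For a scale $L\ge4R_0$, let $\mathcal B_L$ be the set of potentials that are $L/8$-good but not $L/4$-good. These sets cover the event in question.

Fix $\beta_1\in(\beta\rho,\beta)$. Partition $[0,1]^\Lambda$ into congruent cubes of side $\varepsilon\asymp\exp(-L^{\beta_1})$. In each cube that meets $\mathcal B_L$, choose a base point $V\in\mathcal B_L$. It is $L'$-good. By Lemma 11, the part of $\mathcal B_L$ in this cube lies in the union of the sets
$$\big\{V+v:\ |F_k(v)|\le2e^{-(L/8)^\beta}\big\},\qquad 0<W(k)\le L/2. \tag{23}$$

Fix $k$, and take $x$ and $n$ from Lemma 10. Write $T=T(L)=L^{o(1)}$. By Cauchy estimates, $\partial^n_{v_x}F_k/n!$ varies on the cube by at most
$$CL\varepsilon\,(2/\epsilon_{L'})^{n+1}\le\tfrac18e^{-T}.$$
Hence $|\partial_{v_x}^nF_k|\ge\frac18e^{-T}$ throughout the cube.

We use the classical sublevel estimate, as in Rüssmann's KAM theory [R]: if a real function satisfies $|f^{(n)}|\ge a$ on an interval, then $\{|f|\le\delta\}$ has measure at most $Cn(\delta/a)^{1/n}$ there. Apply it in the variable $v_x$, with the other variables fixed. The conditional density of $v_x$ in the cube is at most $C/\varepsilon$. So the conditional probability of (23) is at most
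$$C\varepsilon^{-1}T\big(16e^{T-(L/8)^\beta}\big)^{1/T}\le\exp(-L^{\beta-o(1)}).$$
Since $\beta>d/(d+1)$, (20) shows that a bound of the same form holds for the union over $k$. Average over the cubes and sum over $L$. As $\beta>1/2$, this proves the proposition. ∎

## 6. Proof of Theorem 1 and Corollary 2

Let $u^N$ solve (1) on $\Lambda$, with the restricted initial datum. Outside probability $CR_0^{-p}$, the potential belongs to $\mathcal G$ and has no resonance. Proposition 3(2) then gives
$$|g|^{1/2}u^N(t)=\sum_a\Psi_a(e^{-it\omega}\zeta)\,\phi_a.$$

*Localization.* Apply the bound on $\Psi$ at times $0$ and $t$. This gives
$$|z_a(t)|\le|z_a^0|+2e^{-1.65\mu w_a}\qquad(t\in\mathbb R).$$
By (7) and (8), $\sum_a2e^{-1.65\mu w_a}|\phi_a(x)|\le e^{-\mu\langle x\rangle}$. Undoing the scaling, we get
$$\sup_t|u^N(t,x)|\le\sum_yQ_\Lambda(x,y)e^{-\mu|y|}+e^{-\mu|x|}.$$
By (Loc), the expectation of $\sum_{x,y}e^{\mu|x|/2}Q_\Lambda(x,y)e^{-\mu|y|}$ is at most $C$. Excluding a further event of probability $C/K$, we obtain
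$$\sup_t|u^N(t,x)|\le Ke^{-\mu|x|/2}\qquad\text{for all }x. \tag{24}$$

*Fourier expansion.* By (21), $|\zeta_a|\le e^{-0.9\mu w_a}$. So the function $\theta\mapsto\sum_a\Psi_a(e^{-i\theta}\zeta)\phi_a$ is holomorphic and bounded in $\ell^2$ for $|\operatorname{Im}\theta_a|\le0.04\mu w_a$. Its $k$-th Fourier coefficient has norm at most $Ce^{-0.04\mu W(k)}$. Also $|k\cdot\omega|\le CW(k)$.

List the vectors $k$ in order of increasing weight. By (20),
$$u^N(t)=\sum_{j\ge1}c_j^Ne^{-i\Omega_j^Nt},\qquad (1+|\Omega_j^N|)\,\|c_j^N\|_2\le C|g|^{-1/2}j^{-2}. \tag{25}$$

*Infinite volume.* For each $N\ge R_0$, (24) and (25) hold on an event of probability at least $1-C/K-CR_0^{-p}$. With at least the same probability, they hold for infinitely many $N$. Fix such a potential.

Pass to a subsequence along which each $c_j^N$ converges weakly in $\ell^2$ to some $c_j$, and each $\Omega_j^N$ converges in $[-\infty,\infty]$ to some $\Omega_j$. If $\Omega_j$ is infinite, then $c_j^N\to0$ by (25), and we omit that term. Thus $u^N(t,x)$ converges for all $t$ and $x$ to
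$$u(t)=\sum_jc_je^{-i\Omega_jt},\qquad \sum_j\|c_j\|_2<\infty.$$
This function is almost periodic in $\ell^2$ and satisfies (24). By dominated convergence, it solves the integral form of (1) at every site. The vector field of (1) is locally Lipschitz on $\ell^2$, so $u$ is the unique solution. Since $R_0=|\log|g||/(2\mu)$, Theorem 1 is proved. ∎

For Corollary 2, take $p=2$ and let $K\to\infty$. Let $X_j(V)$ be the proportion of the set $\{2^{-j-1}<|g|\le2^{-j}\}$ on which the conclusion fails. By Fubini's theorem, $\mathbb EX_j\le Cj^{-2}$. Hence $\sum_jX_j<\infty$ almost surely. So $X_j\to0$, which gives density one at $g=0$. ∎
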